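\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setenumerate{label=\rm(\roman*)}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\Fro}{\mathrm{F}}
\newcommand{\T}{^{\mathsf T}}
\DeclareMathOperator*{\Exp}{\mathbf{E}}
\DeclareMathOperator*{\Prob}{\mathbf{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\row}{row}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Learning Linear Functions in Many Quantum Passes]{The Memory Complexity of Learning Linear Functions\\ in Many Quantum Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

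\begin{abstract}
We determine the memory needed to learn a linear function from random examples when the memory is quantum and the examples can be read many times. An algorithm makes $p$ passes over a stream of pairs $(a,\langle a,x\rangle)$, with each $a\in\F_q^n$ uniformly random, and must find $x$. We prove that it needs either $\Omega(\frac1p\cdot n^2\log q)$ qubits or $q^{\Omega(n)}$ samples, for every finite field and every $p$. This is tight for all $p\le n$, where a classical algorithm achieves the same memory with $O(n)$ samples. Earlier work handled $o(\log\log n)$ classical passes, or one pass with a linear number of qubits.

The lower bound applies even to distinguishing the labels from random with exponentially small advantage. We also prove that an algorithm with less memory cannot certify that a random stream has full rank, even if it only has to succeed with probability $q^{-\Omega(n^2)}$, and we give a trade-off for verifiers with a quantum witness. Our proofs carry the hyperpolynomial method of Sherstov and Storozhenko from two-party communication to streams of exponential length.
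\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Parity learning is the basic example of a task in which a shortage of memory has an exponential cost in data. A learner sees random linear equations in an unknown $x\in\F_2^n$, one at a time, and must determine $x$. Gaussian elimination does this with $O(n)$ samples and $O(n^2)$ bits. Steinhardt, Valiant, and Wager~\cite{SVW} conjectured, and Raz~\cite{Raz16} proved, that every learner needs either $\Omega(n^2)$ bits or $2^{\Omega(n)}$ samples. His theorem was soon extended to many other concept classes~\cite{Raz17,GRT18}.

Raz's learner is classical and reads each sample once. Both restrictions have been hard to remove. Garg, Raz, and Tal~\cite{GRT19} showed that a learner with two passes needs $\Omega(n^{3/2})$ bits or $2^{\Omega(\sqrt n)}$ samples. Lyu, Tal, Wu, and Yang~\cite{LTWY} proved that $p$ passes require $n^2/c_p$ bits or $\exp(n/c_p)$ samples, where $c_p=O(100^{3^p})$. This is optimal for constant $p$ and becomes vacuous at $p=\Theta(\log\log n)$. For quantum learners with one pass, Liu, Raz, and Zhan~\cite{LRZ} proved that one needs $\Omega(n^2)$ classical bits, or $\Omega(n)$ qubits, or $2^{\Omega(n)}$ samples. They left open whether a linear number of qubits can suffice. Recent work shows that on other random data streams, quantum memory does give exponential savings~\cite{Zhao,BDJ}.

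We remove the two restrictions at the same time and keep the exponential bound on the number of samples. Below we state our results for learning, distinguishing, and certification, and then describe the proof.

\subsection{Learning problem}
Let $\F=\F_q$ be a finite field. In the \emph{learning problem}, $x\in\F^n$ is uniformly random and the input is a stream $(a_1,\langle a_1,x\rangle),\dots,(a_T,\langle a_T,x\rangle)$, where the $a_t\in\F^n$ are independent and uniform. An algorithm reads this stream $p$ times, in the same order, and keeps $S$ qubits between samples. Classical bits count toward $S$. The computation performed on each sample is unrestricted.

\begin{thm}[Lower bound for learning]\label{thm:learn}
There is an absolute constant $c>0$ such that the following holds for all prime powers $q$ and all $n\ge1/c$. If
\begin{equation}\label{eq:regime}
pS\le cn^2\log q\qquad\text{and}\qquad T\le q^{cn},
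\end{equation}
then a $p$-pass algorithm with $S$ qubits and $T$ samples outputs $x$ with probability at most $q^{-cn}$.
\end{thm}

The dependence on $p$ is best possible, as the following upper bound shows. Its proof is an application of the block Krylov method of Wiedemann and Coppersmith~\cite{Wie,Cop}.

\begin{thm}[Upper bound for learning]\label{thm:upper}
For all prime powers $q$ and all integers $n\ge p\ge1$, there is a classical $p$-pass algorithm with $O(\frac1p\cdot n^2\log q)$ bits and $O(n)$ samples that outputs $x$ with probability at least $2/3$.
\end{thm}

Thus the memory complexity is $\Theta(\frac1p\cdot n^2\log q)$ for all $p\le n$, for both classical and quantum algorithms, and for any number of samples between $\Theta(n)$ and $q^{\Theta(n)}$. For comparison, the algorithm in~\cite{LTWY} uses $O(n^2/\log p)$ bits over $\F_2$. We note that the lower bounds of~\cite{GRT19,LTWY,LRZ} apply to every learning problem given by a two-source extractor, whereas ours relies on linear structure.

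\subsection{Distinguishing problem}
Theorem~\ref{thm:learn} follows from a lower bound for a decision problem. Here the stream consists of independent uniform vectors from a subspace of $\F^n$, which is either the whole space or a uniformly random hyperplane.

\begin{thm}\label{thm:dist}
There is an absolute constant $c>0$ such that for all $q$ and all $n\ge1/c$, the acceptance probabilities in these two cases differ by at most $q^{-cn}$ for every algorithm that satisfies~\eqref{eq:regime}.
\end{thm}

\begin{cor}\label{cor:labels}
There is an absolute constant $c>0$ such that for all $q$ and all $n\ge1/c$, an algorithm that satisfies~\eqref{eq:regime} has advantage at most $q^{-cn}$ in distinguishing the labels $\langle a_t,x\rangle$ from independent uniform labels.
\end{cor}

In particular, consider Raz's encryption scheme~\cite{Raz16}, which encrypts $\mu\in\F$ under the key $x$ as $(a,\langle a,x\rangle+\mu)$. It is unconditionally secure for $q^{cn}$ messages against an adversary with $\frac cp\cdot n^2\log q$ qubits who can replay all the ciphertexts $p$ times.

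\subsection{Certification problem}
Call a stream of vectors \emph{deficient} if it does not span $\F^n$. Deficiency is easy to certify: given a normal vector, one checks it in a single pass with $O(n\log q)$ bits. By guessing this vector, an algorithm accepts every deficient stream with probability at least $q^{-n}$ and never accepts any other stream. We show that full rank has no certificates of this kind, even when the stream is random and exponentially long.

\begin{thm}\label{thm:cert}
There is an absolute constant $c>0$ such that the following hold for all $q$, all $n\ge1/c$, and all $T\le q^{cn}$.
\begin{enumerate}
\item Suppose that a $p$-pass algorithm with $S$ qubits accepts a uniform stream with probability $\alpha$, and accepts each deficient stream with probability at most $\alpha/2$. If $pS\le cn^2\log q$, then $\alpha\le q^{-cn^2}$.
\item Suppose that a $p$-pass verifier with $S$ qubits starts with a witness of $m$ qubits, where $1\le m\le S$ and the witness may depend on the whole stream. Assume that for at least half of all streams some witness is accepted with probability at least $2/3$, and that for deficient streams no witness is accepted with probability above $1/3$. Then $mpS>cn^2\log q$.
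\end{enumerate}
\end{thm}

\subsection{Previous approaches}
The proofs in~\cite{Raz16,Raz17,GRT18} follow the posterior distribution of $x$ given the memory state and discard the rare executions on which it becomes concentrated. This incurs an error of $2^{-\Theta(n)}$. A natural way to handle $p$ passes is to guess the states between passes and then run all passes side by side. The guess costs a factor of $2^{\Theta(pS)}$, so one would need a one-pass bound with error $2^{-\Omega(n^2)}$. No such bound is true, because of the guessing algorithm described above. The papers~\cite{GRT19,LTWY} therefore analyze the passes one after another, with a loss at each. For quantum memory there is a second obstacle, explained in~\cite{LRZ}: discarding executions in a way that depends on $x$ has no satisfactory quantum counterpart.

\subsubsection*{Main idea in \cite{SS}}
Sherstov and Storozhenko~\cite{SS} overcame a similar difficulty in their work on the two-party communication complexity of matrix rank, which builds on that of Sun and Wang~\cite{SW}. That problem also has short certificates. They symmetrize it to a single integer parameter and show that the dominant spectral terms are polynomials of low degree in an exponential of that parameter. They call such functions \emph{hyperpolynomials}. They then construct a univariate dual object that is orthogonal to all hyperpolynomials of low degree and yet has nearly all of its weight on the two parameter values of interest. Polynomials of this kind were used earlier by Koiran, Nesme, and Portier~\cite{KNP} for Simon's problem.

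The argument of~\cite{SS} needs inputs that neither party can decide alone. In our setting, any $O(n)$ consecutive samples reveal the answer, so the spectral analysis of~\cite{SS} does not apply and has to be replaced.

\subsection{Our approach}

\subsubsection*{Many secrets at once}
We run the algorithm on inputs that it was not designed for. Let $f(j)$ be its acceptance probability on samples from $U^\perp$, where $U$ is a random subspace of dimension $j$. Our goal is to prove that $f(0)\approx f(1)$. For the guessing algorithm, $f(j)$ is essentially linear in $q^j$. This suggests a one-pass statement that does hold with very small error, and we prove it: for $j$ up to a small multiple of $n$, the function $f(j)$ is within $q^{-\Omega(n^2)}$ of a polynomial in $q^j$ of low degree. An error this small survives the guessing of intermediate states, so the statement extends to $p$ passes. A dual object $\phi$ of the kind used in~\cite{SS} then gives $f(0)\approx f(1)$.

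\subsubsection*{Dual matrices}
To prove the one-pass statement, we work backward through the stream. The remainder of the computation after time $t$ is described by an acceptance operator $O_t(U)$. We average these operators with the signed weights $\phi(\dim U)$, subject to two constraints on $U$. First, $U$ is orthogonal to a tuple $w$ of vectors, which stands for the samples that the algorithm remembers. Second, $U$ contains a subspace $C$, which stands for its lucky guesses. The resulting matrix $M_t(w,C)$ vanishes at $t=T$ whenever $w$ and $C$ are small, by the orthogonality property of $\phi$. Our task is to bound its norm at $t=0$.

\subsubsection*{Shortening the tuple}
Each step of the stream appends one vector to $w$. The main technical lemma says that once $w$ has $k=\Theta(n)$ entries, it can almost always be replaced by fewer linear combinations of its entries, at the cost of a factor $1+1/T$ in a suitable norm. For classical one-pass algorithms, a similar role is played by the simulation with affine subspaces in~\cite{Raz16}. Our proof never conditions on a memory state. It expands an extremal eigenvector of $M_t(w,C)$ along chains of subspaces of $\F^k$ and shows by Parseval's identity that each term is exponentially small in $nk$. The dimension of the memory enters only once, as the squared Frobenius norm of the identity matrix.

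\section{Preliminaries}

\subsection{General notation}
Throughout, $\F=\F_q$ and logarithms are binary. We write $\I[\cdot]$ for the indicator of a condition. For a subspace $U\subseteq\F^n$, the subspace $U^\perp$ is taken with respect to the form $\langle x,y\rangle=\sum x_iy_i$ and has dimension $n-\dim U$.

A tuple $w=(w_1,\dots,w_m)$ of vectors is identified with the matrix that has these columns, and its length is denoted $|w|$. Repetitions and linear dependencies are allowed. The empty tuple is $\varnothing$. If $Q$ is a matrix with $m$ rows, then $wQ$ is a tuple of linear combinations of the $w_i$. For tuples of equal length, $\langle\theta,w\rangle=\sum\langle\theta_i,w_i\rangle$.

We use the estimate $\prod_{i\ge1}(1-q^{-i})\ge1/4$; see, e.g.,~\cite{SS}. We also need the following standard count, obtained by choosing a basis one vector at a time.

\begin{fact}\label{fact:contain}
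A uniformly random $j$-dimensional subspace of an $N$-dimensional space over $\F$ contains a given $i$-dimensional subspace with probability
\[
\prod_{l=0}^{i-1}\frac{q^j-q^l}{q^N-q^l}\le q^{-(N-j)i}.
\]
\end{fact}

\subsection{Matrix norms}
The spectral, trace, and Frobenius norms of a complex matrix are denoted $\|X\|$, $\|X\|_\Sigma$, and $\|X\|_\Fro$. They satisfy
\[
\|X\|\le\|X\|_\Fro,\qquad\|XY\|_\Fro\le\|X\|_\Fro\|Y\|,\qquad|\tr XY|\le\|X\|_\Sigma\|Y\|.
\]
The adjoint of a quantum channel is a unital completely positive map. Such maps preserve Hermitian matrices, do not increase the spectral norm, and are closed under tensor products. Every matrix $X$ on $S$ qubits has the expansion $X=2^{-S}\sum_P\tr(PX)P$, where $P$ ranges over the $4^S$ Pauli matrices. These are Hermitian, with $\|P\|=1$ and $\|P\|_\Sigma=2^S$.

\subsection{Fourier transform}
Fix a nontrivial additive character $\chi$ of $\F$, and let $C\subseteq\F^n$ be a subspace. The characters of the group $C^\perp$ are the functions $a\mapsto\chi(\langle y,a\rangle)$ for $y\in\F^n/C$. For every subspace $U\supseteq C$ and every $a\in C^\perp$,
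\begin{equation}\label{eq:char}
\sum_{y\in U/C}\chi(\langle y,a\rangle)=\frac{|U|}{|C|}\,\I[a\in U^\perp].
\end{equation}
Parseval's identity, applied entrywise, shows that for any matrices $X_\xi$ indexed by $\xi\in(\F^n/C)^l$,
\begin{equation}\label{eq:parseval}
\Exp_{u\in(C^\perp)^l}\Big\|\sum_\xi\chi(\langle\xi,u\rangle)X_\xi\Big\|_\Fro^2=\sum_\xi\|X_\xi\|_\Fro^2.
\end{equation}

\subsection{Streaming algorithms}
A \emph{$p$-pass algorithm with $S$ qubits} consists of an initial state, a final measurement, and a channel $\Phi_{i,t,a}$ on $S$ qubits for each pass $i$, position $t$, and possible sample $a$. On the stream $(a_1,\dots,a_T)$, pass $i$ applies $\Phi_{i,1,a_1},\dots,\Phi_{i,T,a_T}$ in this order. Classical branching programs of width $2^S$ are a special case. We will use only the following algebraic description of these algorithms.

\begin{defn}\label{def:cost}
A function $F\colon(\F^n)^T\to\mathbb R$ is \emph{elementary of order $D$} if
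\[
F(a_1,\dots,a_T)=\tr\big(\sigma\cdot(\Psi_{1,a_1}\circ\cdots\circ\Psi_{T,a_T})(H)\big),
\]
where the $\Psi_{t,a}$ are unital completely positive maps on $D\times D$ matrices, and $\sigma,H$ are Hermitian with $\|\sigma\|_\Sigma\le1$ and $\|H\|\le1$. A function has \emph{cost at most $\gamma$} if it is a real linear combination of elementary functions of order at most $2^\gamma$, with coefficients whose absolute values sum to at most $2^\gamma$.
\end{defn}

By taking tensor products, one sees that a product of elementary functions of orders $D$ and $D'$ is elementary of order $DD'$. Hence the cost of a product is at most the sum of the costs. The next proposition is a linear-algebraic form of running all passes side by side, a device that goes back to~\cite{GRT19}.

\begin{prop}\label{prop:cost}
The acceptance probability of a $p$-pass algorithm with $S$ qubits, as a function of the stream, has cost at most $2pS$. This remains true if the initial state is replaced by any Hermitian $\sigma$ with $\|\sigma\|_\Sigma\le1$.
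\end{prop}

\begin{proof}
Let $\Phi_i$ be the composed channel of pass $i$, and let $H$ be the accepting measurement operator. Expanding the state in the Pauli basis after each pass but the last gives
\[
\tr\big(H\,\Phi_p\cdots\Phi_1(\sigma)\big)=\sum_{P_1,\dots,P_{p-1}}\tr\big(P_1\Phi_1(\sigma)\big)\tr\big(P_2\Phi_2(2^{-S}P_1)\big)\cdots\tr\big(H\Phi_p(2^{-S}P_{p-1})\big).
\]
Passing to adjoint maps shows that each factor is elementary of order $2^S$. Thus we have a sum of $4^{(p-1)S}$ elementary functions of order $2^{pS}$.
\end{proof}

\begin{defn}
The \emph{profile} of $F\colon(\F^n)^T\to\mathbb R$ is the function
\[
f(j)=\Exp_{\dim U=j}\;\Exp_{a_1,\dots,a_T\in U^\perp}F(a_1,\dots,a_T),\qquad j=0,1,\dots,n,
\]
where $U\subseteq\F^n$ is uniform and the $a_t$ are independent and uniform given $U$.
\end{defn}

\section{The hyperpolynomial approximation}\label{sec:main}

This section proves that the profile of a function of small cost behaves like a hyperpolynomial of low degree. We state the result in dual form.

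\begin{thm}\label{thm:main}
Let $n,h,T$ be positive integers with $h\le n/1200$ and $T\le q^h$. Let $\phi\colon\{0,1,\dots,13h\}\to\mathbb R$ satisfy
\begin{equation}\label{eq:orth}
\sum_j\phi(j)P(q^j)=0\qquad\text{for every polynomial $P$ of degree at most $11h$.}
\end{equation}
If $F\colon(\F^n)^T\to\mathbb R$ has cost at most $\frac1{16}nh\log q$, then its profile satisfies
\[
\Big|\sum_j\phi(j)f(j)\Big|\le6\|\phi\|_1\,q^{-nh/16}.
\]
\end{thm}

In Section~\ref{sec:dualmat}, we use $\phi$ to define a family of dual matrices and a potential function. Section~\ref{sec:fourier} describes the Fourier expansion of these matrices, and Section~\ref{sec:short} proves the lemma on shortening tuples. Section~\ref{sec:process} bounds the potential by means of a random process.

Until the end of Section~\ref{sec:process}, we fix $n,h,T,\phi$ as in the theorem, normalized so that $\|\phi\|_1=1$. We also fix an elementary function $F$ of order $D\le q^{nh/16}$, with $\sigma,H,\Psi_{t,a}$ as in Definition~\ref{def:cost}. We abbreviate
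\[
k=10h,\qquad s=13h.
\]

\subsection{From univariate dual objects to dual matrices}\label{sec:dualmat}
For a subspace $U\subseteq\F^n$, define
\[
O_T(U)=H,\qquad O_{t-1}(U)=\Exp_{a\in U^\perp}\Psi_{t,a}(O_t(U)).
\]
These matrices are Hermitian and have spectral norm at most $1$. Since the samples are independent given $U$, we have $f(j)=\Exp_{\dim U=j}\tr(\sigma O_0(U))$.

\begin{defn}\label{def:M}
For a tuple $w$ of vectors in $\F^n$ and a subspace $C\subseteq\F^n$, define the Hermitian matrix
\[
M_t(w,C)=\sum_{j=0}^s\phi(j)\Exp_{\dim U=j}\Bigg[\I[C\subseteq U]\prod_{i=1}^{|w|}\Big(\frac{|U|}{|C|}\,\I[w_i\in U^\perp]\Big)\,O_t(U)\Bigg].
\]
\end{defn}

In this notation,
\begin{equation}\label{eq:goal}
\Big|\sum_j\phi(j)f(j)\Big|=|\tr(\sigma M_0(\varnothing,\{0\}))|\le\|M_0(\varnothing,\{0\})\|.
\end{equation}

\begin{lem}\label{lem:M}
For all $w$, $C$, and $t$:
\begin{enumerate}
\item $M_t(w,C)$ depends on $w$ only through its length and its span, and it vanishes unless all $w_i\in C^\perp$;
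\item $M_{t-1}(w,C)=\Exp_{a\in C^\perp}\Psi_{t,a}\big(M_t((w,a),C)\big)$ for $t\ge1$;
\item $\|M_t(w,C)\|\le q^{s|w|-(n-s)\dim C}$;
\item $M_T(w,C)=0$ whenever $|w|+\dim C\le11h$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) This is immediate, because $C\subseteq U$ implies $U^\perp\subseteq C^\perp$.

(ii) For $U\supseteq C$, the uniform distribution on $U^\perp$ has density $\frac{|U|}{|C|}\I[a\in U^\perp]$ with respect to the uniform distribution on $C^\perp$. Substitute this in the definition of $O_{t-1}(U)$ and use the linearity of $\Psi_{t,a}$.

(iii) The product in Definition~\ref{def:M} is at most $q^{s|w|}$, and $\Prob[C\subseteq U]\le q^{-(n-s)\dim C}$ by Fact~\ref{fact:contain}.

(iv) By (i), we may assume that the span $W$ of $w$ lies in $C^\perp$. Put $i=\dim C$ and $r=\dim W\le|w|$. Conditioned on $C\subseteq U$, the subspace $U^\perp$ is a uniform $(n-j)$-dimensional subspace of $C^\perp$. Two applications of Fact~\ref{fact:contain} give
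\[
M_T(w,C)=H\sum_{j=0}^s\phi(j)\,q^{(j-i)|w|}\prod_{l=0}^{i-1}\frac{q^j-q^l}{q^n-q^l}\prod_{l=0}^{r-1}\frac{q^{n-j}-q^l}{q^{n-i}-q^l}.
\]
The terms with $j<i$ are correct as well, since the first product vanishes for them. Each numerator in the second product becomes linear in $q^j$ after multiplication by $q^j$. Hence the coefficient of $\phi(j)$ is a polynomial in $q^j$ of degree at most $i+|w|$, and~\eqref{eq:orth} applies.
\end{proof}

We now combine the norms of these matrices into a single quantity.

\begin{defn}\label{def:R}
Put $\beta(C)=q^{-nh/8-(3n/4)\dim C}$. For $|w|\le k$, the \emph{potential} of $w$ at time $t$ is
\[
R_t(w)=\max\Big\{1,\;\max_{C}\frac{\|M_t(w,C)\|}{\beta(C)}\Big\},
\]
where $C$ ranges over all subspaces of $\F^n$.
\end{defn}

\begin{lem}\label{lem:R}
Let $|w|\le k$. Then:
\begin{enumerate}
\item $\|M_t(w,C)\|\le\beta(C)$ whenever $\dim C\ge h$;
\item $R_t(w)\le q^{nh/4}$;
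\item $R_T(w)=1$;
\item if $|w|<k$ and $t\ge1$, then $R_{t-1}(w)\le\Exp_{a\in C^\perp}R_t(w,a)$ for some $C$ with $\dim C<h$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:M}(iii),
\[
\frac{\|M_t(w,C)\|}{\beta(C)}\le q^{sk+nh/8-(n/4-s)\dim C}.
\]
Our parameters satisfy $s<n/4$ and $sk+sh=143h^2\le nh/8$. Therefore the exponent is always at most $nh/4$, and it is at most $0$ when $\dim C\ge h$. This proves (i) and (ii). Item (iii) follows from (i) and Lemma~\ref{lem:M}(iv), because $k+h=11h$.

Item (iv) is trivial if $R_{t-1}(w)=1$. Otherwise, (i) shows that the maximum in Definition~\ref{def:R} is attained at some $C$ with $\dim C<h$. For this $C$,
\[
R_{t-1}(w)=\frac{\|M_{t-1}(w,C)\|}{\beta(C)}\le\Exp_{a\in C^\perp}\frac{\|M_t((w,a),C)\|}{\beta(C)}\le\Exp_{a\in C^\perp}R_t(w,a),
\]
where the second step uses Lemma~\ref{lem:M}(ii) and the fact that $\Psi_{t,a}$ does not increase the spectral norm.
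\end{proof}

\subsection{Fourier expansion of the dual matrices}\label{sec:fourier}
In this section and the next, $t$ is fixed and omitted from the notation. For a tuple $w$ of length $k$ and a subspace $\Lambda\subseteq\F^k$, we write $w\Lambda$ for $wQ$, where the columns of $Q$ are a basis of $\Lambda$. By Lemma~\ref{lem:M}(i), the quantities $M(w\Lambda,C)$ and $R(w\Lambda)$ do not depend on the choice of basis.

Fix $C$. After choosing a basis of $\F^n/C$, we view a tuple $\theta\in(\F^n/C)^k$ as a matrix with $k$ columns, and we write $\row\theta\subseteq\F^k$ for its row space. We write $C+\theta$ for the subspace of $\F^n$ generated by $C$ and the entries of $\theta$. For $w\in(C^\perp)^k$ and subspaces $\Lambda\subseteq\Lambda'\subseteq\F^k$, define
\[
B(\Lambda,\Lambda')=\sum_{\theta:\ \Lambda+\row\theta=\Lambda'}\chi(\langle\theta,w\rangle)\,M(\varnothing,C+\theta).
\]
The dependence of $B$ on $w$ and $C$ is suppressed.

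\begin{lem}\label{lem:B}
Let $w\in(C^\perp)^k$ and $\Lambda\subseteq\Lambda'\subseteq\F^k$. Let the columns of $Q$ be a basis of $\Lambda$, and let the columns of $[\,Q\ \ Q'\,]$ be a basis of $\Lambda'$. Put $m=\dim\Lambda$ and $l=\dim\Lambda'-m$. Then
\begin{align}
B(\Lambda,\Lambda')&=q^{ml}\sum_{\substack{\xi\in(\F^n/C)^l\\ \text{\rm linearly independent}}}\chi(\langle\xi,wQ'\rangle)\,M(wQ,C+\xi),\label{eq:B1}\\
M(w,C)&=M(w\Lambda,C)+\sum_{\Lambda''\supsetneq\Lambda}B(\Lambda,\Lambda'').\label{eq:B2}
\end{align}
\end{lem}

\begin{proof}
Each $\theta$ with $\row\theta\subseteq\Lambda'$ can be written uniquely as $\theta=\zeta Q\T+\xi Q'{}\T$ with $\zeta\in(\F^n/C)^m$ and $\xi\in(\F^n/C)^l$. In these coordinates,
\[
\langle\theta,w\rangle=\langle\zeta,wQ\rangle+\langle\xi,wQ'\rangle,\qquad C+\theta=C+\zeta+\xi.
\]
Moreover, $\Lambda+\row\theta=\Lambda'$ if and only if $\xi$ has rank $l$. Fix such a $\xi$. For every subspace $U\supseteq C$,
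\begin{align*}
\sum_\zeta\chi(\langle\zeta,wQ\rangle)\,\I[C+\zeta+\xi\subseteq U]
&=\I[C+\xi\subseteq U]\prod_{i=1}^m\frac{|U|}{|C|}\,\I[(wQ)_i\in U^\perp]\\
&=q^{ml}\,\I[C+\xi\subseteq U]\prod_{i=1}^m\frac{|U|}{|C+\xi|}\,\I[(wQ)_i\in U^\perp],
\end{align*}
where the first step applies~\eqref{eq:char} to each entry of $\zeta$, and the second uses $|C+\xi|=q^l|C|$. Both ends of this equation vanish if $U\not\supseteq C$. Multiplying by $O(U)$ and averaging over $U$ with the weights $\phi$ gives
\[
\sum_\zeta\chi(\langle\zeta,wQ\rangle)\,M(\varnothing,C+\zeta+\xi)=q^{ml}M(wQ,C+\xi).
\]
Now~\eqref{eq:B1} follows by multiplying by $\chi(\langle\xi,wQ'\rangle)$ and summing over $\xi$.

The case $l=0$ of~\eqref{eq:B1} says that $B(\Lambda,\Lambda)=M(w\Lambda,C)$. In particular, $M(w,C)=B(\F^k,\F^k)$ is the sum of $\chi(\langle\theta,w\rangle)M(\varnothing,C+\theta)$ over all $\theta$. Grouping these terms by the value of $\Lambda+\row\theta$ proves~\eqref{eq:B2}.
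\end{proof}

\subsection{Shortening a tuple}\label{sec:short}
Call $w\in(\F^n)^k$ \emph{exceptional at time $t$} if
\[
R_t(w)>\Big(1+\frac1T\Big)R_t(w\Lambda)\qquad\text{for every proper subspace }\Lambda\subsetneq\F^k.
\]
The following lemma is the core of our proof.

\begin{lem}\label{lem:short}
At any given time, the fraction of tuples in $(\F^n)^k$ that are exceptional is at most $q^{-nh}$.
\end{lem}

\begin{proof}
Fix a subspace $C$ and write $\beta=\beta(C)$. A \emph{chain} is a sequence of subspaces
\[
\mathcal C=(\{0\}=\Lambda_0\subsetneq\Lambda_1\subsetneq\cdots\subsetneq\Lambda_r=\F^k).
\]
Every chain is determined by an ordered basis of $\F^k$ and a set of dimensions, so there are at most $q^{k^2}2^k\le q^{2k^2}$ chains. For $w\in(C^\perp)^k$, a chain $\mathcal C$, and nonnegative integers $e=(e_0,\dots,e_{r-1})$, define
\[
\Pi_{\mathcal C,e}(w)=\prod_{i=0}^{r-1}\left[\Big(\frac{M(w\Lambda_i,C)}{\beta R(w\Lambda_i)}\Big)^{e_i}\,\frac{B(\Lambda_i,\Lambda_{i+1})}{\beta R(w\Lambda_i)}\right],
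\]
with the factors arranged from left to right in order of increasing $i$. Finally, put
\[
Z_C(w)=\sum_{\mathcal C}\sum_e\Big(1+\frac1T\Big)^{-\sum_i(e_i+1)}\|\Pi_{\mathcal C,e}(w)\|_\Fro.
\]

\begin{claim}\label{claim:large}
If $w$ is exceptional, then there is a subspace $C$ with $\dim C<h$ such that $w\in(C^\perp)^k$ and $Z_C(w)\ge1$.
\end{claim}

\begin{proof}
An exceptional tuple has $R(w)>1$. By Lemma~\ref{lem:R}(i), there is a subspace $C$ with $\dim C<h$ and $\|M(w,C)\|=\beta R(w)$. Lemma~\ref{lem:M}(i) then forces $w\in(C^\perp)^k$. Since $M(w,C)$ is Hermitian, it has a unit eigenvector $v$ whose eigenvalue satisfies $|\lambda|=\beta R(w)$. For every proper subspace $\Lambda$, we have
\begin{equation}\label{eq:gap}
\frac{\|M(w\Lambda,C)\|}{|\lambda|}\le\frac{\beta R(w\Lambda)}{|\lambda|}<\Big(1+\frac1T\Big)^{-1}.
\end{equation}
Equation~\eqref{eq:B2} gives $(\lambda I-M(w\Lambda,C))v=\sum_{\Lambda'\supsetneq\Lambda}B(\Lambda,\Lambda')v$. By~\eqref{eq:gap}, the matrix on the left can be inverted by a geometric series, so that
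\begin{equation}\label{eq:resolvent}
v=\sum_{\Lambda'\supsetneq\Lambda}\;\sum_{e\ge0}\lambda^{-e-1}M(w\Lambda,C)^eB(\Lambda,\Lambda')\,v.
\end{equation}
Start from~\eqref{eq:resolvent} with $\Lambda=\{0\}$. In each term with $\Lambda'\ne\F^k$, replace the rightmost $v$ by its expansion~\eqref{eq:resolvent} for the subspace $\Lambda'$, and continue in this way. After at most $k$ rounds, we reach the absolutely convergent expansion
\[
v=\sum_{\mathcal C}\sum_e\;\prod_i\Big(\frac{\beta R(w\Lambda_i)}{\lambda}\Big)^{e_i+1}\cdot\Pi_{\mathcal C,e}(w)\,v.
\]
Taking norms and using~\eqref{eq:gap} once more gives $1\le Z_C(w)$.
\end{proof}

\begin{claim}\label{claim:small}
For all $C$, $\mathcal C$, and $e$,
\[
\Exp_{w\in(C^\perp)^k}\|\Pi_{\mathcal C,e}(w)\|_\Fro^2\le D\,q^{(2k-n/2)k}.
\]
\end{claim}

\begin{proof}
Choose a basis of $\F^k$ in which each $\Lambda_i$ is spanned by an initial segment. Let $Q_i$ consist of the basis vectors that span $\Lambda_i$, and write $Q_{i+1}=[\,Q_i\ \ Q_i'\,]$. Let $X_i$ be the product of the first $i$ bracketed factors of $\Pi_{\mathcal C,e}(w)$. Thus $X_0=I$ and $X_r=\Pi_{\mathcal C,e}(w)$. By~\eqref{eq:B1}, the matrix $X_i$ is a function of $wQ_i$.

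Fix $i$ and condition on $wQ_i$. Put $l=\dim\Lambda_{i+1}-\dim\Lambda_i$. The tuple $wQ_i'$ is still uniform on $(C^\perp)^l$. The number $\rho=R(wQ_i)$ and the matrix $Y=X_i\,(M(wQ_i,C)/(\beta\rho))^{e_i}$ are now fixed, and $\|Y\|_\Fro\le\|X_i\|_\Fro$ by the definition of $R$. Therefore
\begin{align*}
\Exp\big[\|X_{i+1}\|_\Fro^2\mid wQ_i\big]
&\le\frac{q^{2kl}}{(\beta\rho)^2}\sum_{\xi}\|Y\,M(wQ_i,C+\xi)\|_\Fro^2\\
&\le\frac{q^{2kl}}{(\beta\rho)^2}\cdot q^{nl}\cdot\|Y\|_\Fro^2\,\big(\beta\rho\,q^{-3nl/4}\big)^2\\
&\le q^{(2k-n/2)l}\,\|X_i\|_\Fro^2,
\end{align*}
where $\xi$ ranges over the linearly independent tuples in $(\F^n/C)^l$. Here the first step uses~\eqref{eq:B1} and Parseval's identity~\eqref{eq:parseval}. The second step is valid because there are at most $q^{nl}$ tuples $\xi$, and each has $\beta(C+\xi)=\beta q^{-3nl/4}$. The claim follows by induction on $i$, since $\|X_0\|_\Fro^2=D$ and the increments $l$ sum to $k$.
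\end{proof}

We have $\sum_{e\ge0}(1+1/T)^{-e-1}=T$, and every chain has $r\le k$. Hence Claim~\ref{claim:small} and the Cauchy--Schwarz inequality give
\[
\Exp_{w\in(C^\perp)^k}Z_C(w)\le q^{2k^2}\,T^k\sqrt D\;q^{k^2-nk/4}.
\]
There are at most $q^{nh}$ subspaces $C$ of dimension less than $h$, and each has $|C^\perp|\le q^n$. By Claim~\ref{claim:large} and Markov's inequality, the fraction of exceptional tuples is at most
\[
q^{nh}\,q^{3k^2}\,T^k\sqrt D\;q^{-nk/4}\le q^{nh+300h^2+10h^2+nh/32-5nh/2}\le q^{-nh},
\]
where the first step uses $k=10h$, $T\le q^h$, and $D\le q^{nh/16}$, and the second uses $h\le n/1200$.
\end{proof}

\subsection{Bounding the potential}\label{sec:process}
We define random tuples $w^{(0)},u^{(1)},w^{(1)},\dots,u^{(T)},w^{(T)}$, with $|w^{(t)}|<k$ and $w^{(0)}=\varnothing$. Step $t$ of the process is as follows.
\begin{enumerate}[label=\arabic*.]
\item Let $C$ be a subspace given by Lemma~\ref{lem:R}(iv) for $w^{(t-1)}$. Draw a uniform $a\in C^\perp$ and put $u^{(t)}=(w^{(t-1)},a)$.
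\item If $|u^{(t)}|<k$, put $w^{(t)}=u^{(t)}$.
\item If $|u^{(t)}|=k$ and $u^{(t)}$ is not exceptional at time $t$, put $w^{(t)}=u^{(t)}\Lambda$ for a proper subspace $\Lambda$ with $R_t(u^{(t)})\le(1+1/T)R_t(u^{(t)}\Lambda)$.
\item If $u^{(t)}$ is exceptional at time $t$, \emph{halt}. All later tuples are undefined.
\end{enumerate}
The choices of $\Lambda$ make these tuples far from uniform. The next lemma shows that no single tuple is likely. It is an analogue of the reachability estimate for affine branching programs in~\cite{Raz16}.

\begin{lem}\label{lem:spread}
For all $t\le T$ and $z\in(\F^n)^k$, we have $\Prob[u^{(t)}=z]\le(Tq^{2k+h-n})^k$.
\end{lem}

\begin{proof}
Put $\kappa=q^{2k+h-n}$. For tuples $w$ and $z$, let $N(w,z)$ be the number of matrices $Q$ with linearly independent columns such that $wQ=z$. Thus $N(w,\varnothing)=1$. If $w$ is undefined, we set $N(w,z)=0$. We prove by induction on $t$ that for every $z$ of length $i\le k$,
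\begin{equation}\label{eq:spread}
\Exp N(w^{(t)},z)\le(t\kappa)^i\qquad\text{and, if $t\ge1$,}\qquad\Exp N(u^{(t)},z)\le(t\kappa)^i,
\end{equation}
with the convention $0^0=1$. The lemma is the case $i=k$, because $u^{(t)}=z$ implies $N(u^{(t)},z)\ge1$.

The cases $t=0$ and $i=0$ are trivial, so let $t,i\ge1$. When $w^{(t)}$ is defined, it equals $u^{(t)}Q$ for a matrix $Q$ with independent columns, and hence $N(w^{(t)},z)\le N(u^{(t)},z)$. It remains to bound the latter quantity. Write $w=w^{(t-1)}$ and $u^{(t)}=(w,a)$, and classify the matrices $Q$ with $u^{(t)}Q=z$ by their last row $y\in\F^i$.

The matrices with $y=0$ contribute $N(w,z)$. For $y\ne0$, fix an invertible $i\times i$ matrix $G$ with $yG=(0,\dots,0,1)$, and write
\[
QG=\begin{bmatrix}Q'&v\\0&1\end{bmatrix},\qquad zG=(z',z''),
\]
where $z'$ has length $i-1$. Then $Q'$ has independent columns, $wQ'=z'$, and $a=z''-wv$. Given the process up to $w$, there are $N(w,z')$ choices for $Q'$ and at most $q^k$ choices for $v$. Each choice prescribes the value of $a$, which is uniform on a set of size at least $q^{n-h}$. Summing over the at most $q^k$ rows $y$ and using the inductive hypothesis, we obtain
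\[
\Exp N(u^{(t)},z)\le((t-1)\kappa)^i+\kappa\,((t-1)\kappa)^{i-1}\le(t\kappa)^i.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:R0}
$R_0(\varnothing)\le6$.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:short} and~\ref{lem:spread} and a union bound over $t$,
\[
\Prob[\text{the process halts}]\le T\cdot q^{nk-nh}\cdot(Tq^{2k+h-n})^k\le q^{h+220h^2-nh}\le q^{-nh/4}.
\]
Let $Y_t=R_t(w^{(t)})$ if $w^{(t)}$ is defined, and $Y_t=0$ otherwise. By construction,
\[
\Exp Y_{t-1}\le\Big(1+\frac1T\Big)\Exp Y_t+q^{nh/4}\Prob[\text{the process halts in step $t$}],
\]
where the last term uses Lemma~\ref{lem:R}(ii). Moreover, $Y_T\le1$ by Lemma~\ref{lem:R}(iii). Combining these inequalities for $t=1,\dots,T$ gives
\[
R_0(\varnothing)=Y_0\le\Big(1+\frac1T\Big)^T\big(1+q^{nh/4}\Prob[\text{the process halts}]\big)\le6.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\|\phi\|_1=1$. For an elementary function of order at most $q^{nh/16}$, equation~\eqref{eq:goal} and Lemma~\ref{lem:R0} give
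\[
\Big|\sum_j\phi(j)f(j)\Big|\le\beta(\{0\})R_0(\varnothing)\le6q^{-nh/8}.
\]
A function of cost at most $\frac1{16}nh\log q$ is a linear combination of such functions, with coefficients of total absolute value at most $q^{nh/16}$. The theorem follows because the profile is linear in $F$.
\end{proof}

\section{Memory lower bounds}

We now apply Theorem~\ref{thm:main}. Section~\ref{sec:univ} supplies the dual object $\phi$ and derives a single inequality for profiles. Sections~\ref{sec:learn} and~\ref{sec:cert} deduce our lower bounds from it.

\subsection{Univariate dual object}\label{sec:univ}
Sherstov and Storozhenko~\cite{SS} construct dual objects with the properties below from the Cauchy binomial theorem. For the parameters that we need, Lagrange interpolation gives a short derivation.

\begin{lem}\label{lem:phi}
Let $h\ge1$. There is a function $\phi\colon\{0,1,\dots,13h\}\to\mathbb R$ that satisfies~\eqref{eq:orth} and has
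\[
\phi(0)=1,\qquad\sum_{j\ge2}|\phi(j)|\le8q^{-h},\qquad\|\phi\|_1\le18.
\]
\end{lem}

\begin{proof}
Put $d=11h$, $y_0=q$, and $y_l=q^{1+h+l}$ for $l=1,\dots,d$. Every polynomial $P$ of degree at most $d$ satisfies
\[
P(1)=\sum_{l=0}^d\lambda_lP(y_l),\qquad\text{where }\lambda_l=\prod_{m\ne l}\frac{1-y_m}{y_l-y_m}.
\]
Define $\phi(0)=1$, $\phi(1)=-\lambda_0$, and $\phi(1+h+l)=-\lambda_l$ for $l\ge1$, and let $\phi$ vanish elsewhere. Since $1+h+d\le13h$, this function is well defined, and it satisfies~\eqref{eq:orth}. For $l\ge1$,
\[
|\lambda_l|\le\frac1{q^{h+l}-1}\prod_{1\le m<l}\frac1{q^{l-m}-1}\prod_{m>l}\frac1{1-q^{l-m}}\le2q^{-h-l}\cdot1\cdot4.
\]
Summing over $l\ge1$ gives the bound $8q^{-h}$. Taking $P=1$ shows that $\lambda_0=1-\sum_{l\ge1}\lambda_l$, whence $\|\phi\|_1\le2+16q^{-h}\le18$.
\end{proof}

\begin{thm}\label{thm:master}
Let $1\le h\le n/1200$ and $T\le q^h$. Let $F\colon(\F^n)^T\to[0,\infty)$ have cost at most $\frac1{16}nh\log q$. Then its profile satisfies
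\begin{equation}\label{eq:master}
|f(0)-f(1)|\le8q^{-h}\max_{j\ge1}f(j)+108\,q^{-nh/16}.
\end{equation}
In particular, if $h\ge4$ and $f(j)\le f(0)/2$ for all $j\ge1$, then
\begin{equation}\label{eq:onesided}
f(0)\le432\,q^{-nh/16}.
\end{equation}
\end{thm}

\begin{proof}
Take $\phi$ from Lemma~\ref{lem:phi}. Since $\phi(0)=1$ and $\sum_j\phi(j)=0$,
\[
\sum_j\phi(j)f(j)=f(0)-f(1)+\sum_{j\ge2}\phi(j)(f(j)-f(1)).
\]
The left side is at most $108q^{-nh/16}$ in absolute value, by Theorem~\ref{thm:main}. The last sum is at most $8q^{-h}\max_{j\ge1}f(j)$ in absolute value, because $f$ is nonnegative. This proves~\eqref{eq:master}. Under the additional hypotheses,~\eqref{eq:master} gives $f(0)/2\le f(0)/4+108q^{-nh/16}$, which is~\eqref{eq:onesided}.
\end{proof}

In the rest of this section, $h=\lfloor n/1200\rfloor$ and $c>0$ is a sufficiently small absolute constant. For $n\ge1/c$, we then have $h\ge n/2400$ and $h\ge4$. Moreover, $T\le q^{cn}$ implies $T\le q^h$, and every function of cost at most $15cn^2\log q$ meets the cost hypothesis of Theorem~\ref{thm:master}.

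\subsection{Distinguishing and learning}\label{sec:learn}

\begin{proof}[Proof of Theorem~\ref{thm:dist}]
Let $F$ be the acceptance probability of the algorithm. It takes values in $[0,1]$ and has cost at most $2pS$ by Proposition~\ref{prop:cost}. The two probabilities in the theorem are $f(0)$ and $f(1)$. By~\eqref{eq:master}, they differ by at most $116q^{-h}\le q^{-cn}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:labels}]
View the labeled samples as vectors in $\F^{n+1}$, and let $f$ be the profile of the algorithm. Then $f(0)$ is its acceptance probability on uniform labels. Let $\alpha$ be its acceptance probability on the labels $\langle a_t,x\rangle$.

A random line $U\subseteq\F^{n+1}$ lies in $\F^n\times\{0\}$ with probability $\tau=(q^n-1)/(q^{n+1}-1)\le1/2$. Otherwise, it is spanned by $(x,-1)$ for a uniform $x$. Therefore
\[
f(1)=(1-\tau)\alpha+\tau\alpha',
\]
where $\alpha'$ is the acceptance probability when the $a_t$ come from a random hyperplane of $\F^n$ and the labels are uniform.

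Let $c'$ be the constant of Theorem~\ref{thm:dist}. That theorem, in dimension $n+1$, gives $|f(1)-f(0)|\le q^{-c'n}$. Every fixed sequence of labels can be built into the channels, which yields an algorithm for streams over $\F^n$. Applying Theorem~\ref{thm:dist} in dimension $n$ and averaging over the labels gives $|\alpha'-f(0)|\le q^{-c'n}$. It follows that $|\alpha-f(0)|\le3q^{-c'n}\le q^{-cn}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
Let $\alpha$ be the success probability, and let $\{H_x\}$ be the final measurement. Then $\alpha\le q^{-n}\sum_x\tr H_x=q^{-n}2^S$. This settles the case $S\le\frac12n\log q$.

In the other case, we build a distinguisher for streams of length $T+n$. It runs the learner on the first $T$ samples and ignores the rest, except in the final pass. There it measures and stores the output $\hat x$ of the learner, and it accepts if the last $n$ samples all agree with $\hat x$. This takes at most $\max\{S,\lceil n\log q\rceil+1\}\le4S$ qubits. The distinguisher accepts with probability at least $\alpha$ on true labels, and with probability $q^{-n}$ on uniform labels. For small enough $c$, Corollary~\ref{cor:labels} applies to it with its own constant $c''$, and we conclude that $\alpha\le q^{-n}+q^{-c''n}\le q^{-cn}$.
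\end{proof}

\subsection{Certification}\label{sec:cert}
The second part of the next proof removes the witness by taking the trace of a power of the acceptance operator. This is a standard technique in the study of quantum proofs; see~\cite{MW}.

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Note that for $j\ge1$, the profile $f(j)$ is an average over deficient streams only.

(i) Here $f(0)=\alpha$ and $f(j)\le\alpha/2$ for all $j\ge1$. Proposition~\ref{prop:cost} and~\eqref{eq:onesided} give $\alpha\le432q^{-nh/16}\le q^{-cn^2}$.

(ii) Suppose that $mpS\le cn^2\log q$. For a stream $a$, let $E(a)$ be the operator on $m$ qubits such that the witness $\rho$ is accepted with probability $\tr(\rho E(a))$. Thus $0\preceq E(a)\preceq I$. Put $r=m+2$ and $F(a)=\tr(E(a)^r)$. The assumptions on the verifier give
\[
f(0)\ge\frac12\Big(\frac23\Big)^r,\qquad f(j)\le\frac{2^m}{3^r}=\frac14\Big(\frac23\Big)^r\quad(j\ge1).
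\]
Write $E(a)=\sum_Pe_P(a)P$ in the Pauli basis, where $e_P(a)=\tr(2^{-m}PE(a))$. Since $\|2^{-m}P\|_\Sigma=1$, Proposition~\ref{prop:cost} shows that each $e_P$ has cost at most $2pS$. Now
\[
F=\sum_{P_1,\dots,P_r}\operatorname{Re}\tr(P_1\cdots P_r)\;e_{P_1}\cdots e_{P_r}
\]
has cost at most $2pSr+2mr+m\le15mpS$, where we used $m\le S$ and $r\le3m$. Hence~\eqref{eq:onesided} applies and gives $f(0)\le432q^{-nh/16}$. On the other hand, $f(0)\ge2^{-3m-1}\ge\frac12q^{-3cn^2}$. For small enough $c$, these two bounds contradict each other.
\end{proof}

\section{Memory upper bounds}

We close by proving Theorem~\ref{thm:upper}. The algorithm is a simplified form of the block Wiedemann algorithm~\cite{Wie,Cop}. We first check that a random matrix has a full block Krylov space of small depth.

\begin{lem}\label{lem:krylov}
Let $64\le b\le n$ and $m=\lceil2n/b\rceil$. Let $E$ consist of the first $b$ columns of the identity matrix of order $n$. For a uniformly random $A\in\F^{n\times n}$, the matrix $[\,E\ \ AE\ \cdots\ A^{m-1}E\,]$ has rank $n$ with probability at least $15/16$.
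\end{lem}

\begin{proof}
Place the columns of $E$ in a first-in, first-out queue, and call them generation $0$. Let $L$ denote the span of all vectors that have ever entered the queue. While $L\ne\F^n$ and the queue is nonempty, remove a vector $z$ and reveal $Az$. If $Az\notin L$, add it to the queue as a member of the next generation. Otherwise, record a \emph{failure}.

The vectors that enter the queue are linearly independent, so each $Az$ is uniform given the past. The expected number of failures while $L$ has codimension $i$ is therefore at most $1/(q^i-1)$, and the expected total is less than $2$. By Markov's inequality, there are fewer than $b/2$ failures with probability at least $1-4/b\ge15/16$.

In that event, the queue never empties and the process ends with $L=\F^n$. Every generation before the last has more than $b/2$ members, so the last generation has index less than $2n/b\le m$. Since the vectors of generation $i$ are columns of $A^iE$, the lemma follows.
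\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $p<64$, store $n+2$ samples and solve the resulting system. It has full rank with probability at least $1-q^{-2}\ge3/4$.

For $p\ge64$, put $b=\lceil64n/p\rceil$, so that $64\le b\le n$. Let $m$ and $E$ be as in Lemma~\ref{lem:krylov}. A block of $n$ samples gives a uniform matrix $A$, row by row, along with $y=Ax$. Define
\[
K=[\,E\ \ AE\ \cdots\ A^{m-1}E\,],\qquad K'=[\,E\ \ A\T E\ \cdots\ (A\T)^{m-1}E\,].
\]
The matrix $A$ is invertible with probability at least $1/4$. By Lemma~\ref{lem:krylov}, applied to $A$ and to $A\T$, all three of $A,K,K'$ have rank $n$ with probability at least $1/8$. This happens exactly when $G=K'{}\T AK$ has rank $n$. In that case the system $Gu=K'{}\T y$ is solvable, and every solution $u$ satisfies $Ku=x$.

The first pass stores $y$. Each later pass can multiply a stored $n\times(b+1)$ matrix by $A$. In $2m-1$ further passes, the algorithm computes and stores the matrices $E\T A^i[\,E\ \ y\,]$ for $i\le2m-1$. These determine $G$ and $K'{}\T y$. If $G$ has rank $n$, the algorithm finds a solution $u$ and evaluates $Ku$ by Horner's rule in at most $m$ more passes.

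The number of passes is at most $3m\le6n/b+3\le p$. The memory holds $O(nb+mb^2)=O(n^2/p)$ field elements. Finally, we run this procedure on nine disjoint blocks of samples during the same passes and use any block for which $G$ has rank $n$. The failure probability is at most $(7/8)^9<1/3$.
\end{proof}

\end{document}
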